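\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[finite time blow-up]{Finite time blow-up for the radial Zakharov system and for
fractional Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that radial solutions of the Zakharov system with negative energy blow up in finite
time in dimensions two, three and four. This removes the alternative of infinite time blow-up
from a theorem of Merle of 1996. We prove the same for the mass-critical fractional
Schr\"odinger equation and for the half-wave equation in dimensions $d\ge2$. The proofs use a
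virial whose weight is a power near the origin. Its sign is obtained by the real variable
method that Li and Rodrigo developed for nonlocal transport.
\end{abstract}
\maketitle

\section{Introduction and main results}

This paper concerns two focusing dispersive models. The first is the Zakharov system \cite{Z}
\begin{align}\label{Z}
\begin{cases}
iu_t+\Delta u=nu,\\
n_t+\dv v=0,\qquad v_t+\nabla(n+|u|^2)=0,
\end{cases}
\qquad (t,x)\in[0,T)\times\bR^d,
\end{align}
where $u$ is complex, $n$ is real and $v$ is a real vector field. Eliminating $v$ gives
$n_{tt}-\Delta n=\Delta|u|^2$. The mass and the energy are
\begin{align*}
m=\int|u|^2,\qquad H=\int\Bigl(|\nabla u|^2+n|u|^2+\frac12n^2+\frac12|v|^2\Bigr).
\end{align*}
By a \emph{finite energy solution} we mean a distributional solution in the class
$C([0,T);H^1\times L^2\times L^2)$ for which $m$ and $H$ are constant. Such solutions exist
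locally in time; see \cite{BC,GTV} for $d=2,3$ and \cite{CHN} for $d=4$. A solution is
\emph{radial} if $u$ and $n$ are radial and $v$ is a radial function times $x/|x|$.

The system was introduced to describe the collapse of Langmuir waves. Merle \cite{M} proved
that for $d=2,3$ a radial solution with $H<0$ blows up in finite \emph{or infinite} time, and
left open whether the time is always finite. The same alternative appears in the description
of radial solutions below the ground state, by Guo, Nakanishi and Wang \cite{GNW} for $d=3$
and by Guo and Nakanishi \cite{GN} for $d=4$. Special solutions with finite blow-up time were
constructed by Glangetas and Merle \cite{GM} for $d=2$ and by Krieger and Schmid \cite{KS} for
$d=4$. In the physical dimension $d=3$, to our knowledge, no finite energy solution has been
shown to blow up in finite time.

The second model is the fractional Schr\"odinger equation
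\begin{align}\label{F}
iu_t=\Lambda^{2s}u-|u|^{p-1}u,\qquad \Lambda=(-\Delta)^{1/2},\quad \tfrac12\le s<1,
\end{align}
with energy $E=\frac12\|\Lambda^su\|_2^2-\frac1{p+1}\|u\|_{p+1}^{p+1}$. It is mass-critical
when $p=1+4s/d$, and it is called the half-wave equation when $s=\frac12$. For radial data with
$E<0$, $d\ge2$ and $s>\frac12$, Boulenger, Himmelsbach and Lenzmann \cite{BHL} proved finite
time blow-up in a mass-supercritical range. In the critical case they obtained only blow-up in
finite or infinite time. For the supercritical half-wave equation, Bellazzini, Georgiev and
Visciglia \cite{BGV} obtained inflation of norms. Finite time blow-up is known for a Hartree
nonlinearity \cite{FL}, and for certain solutions of \eqref{F} near the ground state
\cite{KLR,Lan}.

We prove that the blow-up time is finite in these problems:
\begin{itemize}
\item for all radial solutions of \eqref{Z} with $H<0$ and $d=2,3,4$, and for $d=3,4$ also in
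the whole blow-up region below the ground state (Theorems \ref{thmZ} and \ref{thmZ4});
\item for all radial solutions of \eqref{F} with $E<0$ and $d\ge2$, in the mass-critical case
for $\frac12\le s<1$, and in the mass-supercritical, energy-subcritical case for $s=\frac12$
(Theorem \ref{thmF}).
\end{itemize}
Nonradial data, $d=1$ and $s<\frac12$ are not treated.

The method comes from nonlocal transport. C\'ordoba, C\'ordoba and Fontelos \cite{CCF} proved
blow-up for $\theta_t+(\mathcal H\theta)\theta_x=0$, with $\mathcal H$ the Hilbert transform,
by pairing $\mathcal H\theta$ with $\theta_x$ against a power of $x$. The pairing has a sign,
and it dominates the functional whose derivative it is. Li and Rodrigo \cite{LR} showed that
such inequalities follow from a pointwise lower bound for a kernel, valid under a symmetry
assumption, together with Hardy's inequality. In \cite[Sections 4 and 5]{LR} they reach the
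kernel by writing $2g'(x)(g(x)-g(y))=\partial_x(g(x)-g(y))^2$ and integrating by parts. We
apply this idea to the pairing in the virial identity. For $a,R>0$ and $r=|x|$ put
\begin{align}\label{w}
w=\frac{r^a}{R^a+r^a},\qquad X=(1-w)x,\qquad \chi=d-\dv X=(d+a)w-aw^2 .
\end{align}
The usual localized virial \cite{OT,M,BHL} has $X=x$ near the origin, so that localization
gains nothing there. With the power weight \eqref{w} and the right $a$, the gain dominates
the virial itself. This gives exponential growth, at a rate which increases as $R$ decreases.
Letting $R$ tend to zero then gives blow-up in finite time. Virials on small time-dependent
scales were used in \cite{MRS} for a different purpose, namely to bound blow-up rates.

Section 2 contains the pointwise bound and the weighted inequality for $\Lambda^{2s}$.
Section 3 contains the argument that shrinks $R$. In Section 4 we treat \eqref{F}. In Section 5
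we treat \eqref{Z} for $d=2,3$, where the weighted inequality is local. In Section 6 one more
use of Hardy's inequality gives the case $d=4$. We write $\langle f,g\rangle=\re\int f\bar g$
and $\mathcal Bu=X\cdot\nabla u+\frac12(\dv X)u$. The operator $\mathcal B$ is skew-symmetric.

\section{A weighted inequality for radial functions}

In this section $d\ge2$, $\frac12\le s<1$ and $a=2s$. Constants depend only on $d$ and $s$.

\begin{lem}[Hardy]\label{hardy}
We have
\begin{align*}
\iint_{|x|\le|y|}\frac{|f(x)||f(y)|}{|y|^d}\,dx\,dy\lesssim\|f\|_2^2,
\qquad \bigl\||x|^{-s}f\bigr\|_2\lesssim\|\Lambda^sf\|_2 .
\end{align*}
\end{lem}
\begin{proof}
For the first bound use $2|f(x)||f(y)|\le\lambda|f(x)|^2+\lambda^{-1}|f(y)|^2$ with
$\lambda=(|x|/|y|)^{d/2}$. The second is the fractional Hardy inequality, valid as $2s<d$.
\end{proof}

Let $Y=x-X=wx$, so that $\dv Y=\chi$, and define
\begin{align*}
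b(x,y)=(d+2s)\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^2}-\frac{\chi(x)+\chi(y)}2 .
\end{align*}

\begin{prop}[A lower bound for the kernel]\label{kernel}
Let $r=|x|$ and $\tau=|y|$. Then
\begin{align}\label{b}
b(x,y)=s\bigl(w(r)^2+w(\tau)^2\bigr)
+\frac{d+2s}2\,\frac{(w(r)-w(\tau))(r^2-\tau^2)}{|x-y|^2}\ge0 .
\end{align}
If $\frac14<\tau/r<4$ and $\tau\ne r$, then
\begin{align}\label{bav}
\int_{\mathbb S^{d-1}}\frac{b(x,\tau\omega)}{|x-\tau\omega|^{d+2s}}\,d\omega
\gtrsim w(r)\int_{\mathbb S^{d-1}}\frac{d\omega}{|x-\tau\omega|^{d+2s}}
\approx\frac{w(r)}{r^{d-1}|r-\tau|^{1+2s}} .
\end{align}
\end{prop}
\begin{proof}
Formula \eqref{b} follows from \eqref{w} and
\begin{align*}
Y(x)-Y(y)=\frac{w(r)+w(\tau)}2(x-y)+\frac{w(r)-w(\tau)}2(x+y).
\end{align*}
It is nonnegative because $w$ is increasing. We have $rw'=2sw(1-w)$, and both $w$ and $1-w$
vary by bounded factors on $[r/4,4r]$. Hence for $\tau$ in this interval
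\begin{align*}
b(x,y)\gtrsim w(r)^2+w(r)(1-w(r))\frac{(r-\tau)^2}{|x-y|^2}.
\end{align*}
Since $|x-\tau\omega|^2=(r-\tau)^2+r\tau|x/r-\omega|^2$ and $|r-\tau|\le3r$, for each
$\sigma>0$ we have
\begin{align*}
\int_{\mathbb S^{d-1}}|x-\tau\omega|^{1-d-\sigma}\,d\omega\approx r^{1-d}|r-\tau|^{-\sigma}.
\end{align*}
Use this with $\sigma=1+2s$ and $\sigma=3+2s$, and note that $w^2+w(1-w)=w$.
\end{proof}

To record the gain we cut a radial function $u$ into dyadic pieces. Let $I=(\frac12,2)$, and for
$j\in\mathbb Z$ let $u_j(r)=2^{jd/2}u(2^jr)$ on $I$. Put
\begin{align*}
m_j=\int_I|u_j|^2,\qquad
q_j=\iint_{I\times I}\frac{|u_j(r)-u_j(\tau)|^2}{|r-\tau|^{1+2s}}\,dr\,d\tau,\qquad
D_R(u)=\sum_j\frac{q_j}{R^{2s}+2^{2sj}} .
\end{align*}
The last estimate in \eqref{bav} and Lemma \ref{hardy} give
\begin{align}\label{sums}
\sum_jm_j\approx\|u\|_2^2,\qquad \sum_j2^{-2sj}(q_j+m_j)\lesssim\|\Lambda^su\|_2^2 .
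\end{align}

\begin{lem}\label{main}
There are $c_0,C>0$ such that for all radial $u\in H^{2s}(\bR^d)$ and all $R\in2^{\mathbb Z}$,
\begin{align*}
2\langle\Lambda^{2s}u,\mathcal Bu\rangle
\le2s\|\Lambda^su\|_2^2-c_0D_R(u)+CR^{-2s}\|u\|_2^2 .
\end{align*}
\end{lem}
\begin{proof}
Replacing $u$ by $R^{d/2}u(Rx)$, we may take $R=1$. The functions $X$ and $\dv X$ are bounded
and Lipschitz, and $H^{2s}\subset H^1$. So by density we may assume $u\in C_c^\infty$. Recall that
\begin{align*}
\langle\Lambda^{2s}f,g\rangle
=c_{d,s}\iint\frac{\re\bigl[(f(x)-f(y))\overline{(g(x)-g(y))}\bigr]}{|x-y|^{d+2s}}\,dx\,dy .
\end{align*}
For $f=u$ and $g=2X\cdot\nabla u$ the numerator equals
\begin{align*}
\bigl(X(x)\cdot\nabla_x+X(y)\cdot\nabla_y\bigr)|u(x)-u(y)|^2 .
\end{align*}
We integrate by parts, as in \cite{LR} (see also \cite{DFW}). The boundary term on
$|x-y|=\epsilon$ is $O(\epsilon^{2-2s})$. For $g=\psi u$ with $\psi=\dv X$ the numerator equals
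\begin{align*}
\frac{\psi(x)+\psi(y)}2|u(x)-u(y)|^2+\frac{\psi(x)-\psi(y)}2\bigl(|u(x)|^2-|u(y)|^2\bigr).
\end{align*}
Adding the two and using $X=x-Y$, we obtain
\begin{align}\label{ident}
2s\|\Lambda^su\|_2^2-2\langle\Lambda^{2s}u,\mathcal Bu\rangle
=c_{d,s}\iint\frac{F(x,y)}{|x-y|^{d+2s}}\,dx\,dy,
\end{align}
where $F$ is the symmetric function
\begin{align*}
F=b(x,y)|u(x)-u(y)|^2+\frac{\chi(x)-\chi(y)}2\bigl(|u(x)|^2-|u(y)|^2\bigr).
\end{align*}

Case 1: $\frac14<|y|/|x|<4$. Call this region $\mathcal N$, and set
\begin{align*}
G=\iint_{\mathcal N}w(x)\frac{|u(x)-u(y)|^2}{|x-y|^{d+2s}}\,dx\,dy .
\end{align*}
Since $u$ is radial, \eqref{bav} shows that the first term of $F$ contributes at least $cG$.
It also shows that $G\gtrsim\sum_jw(2^j)2^{-2sj}q_j=D_1(u)$. On $\mathcal N$ we have
$|\chi(x)-\chi(y)|\lesssim w(x)|x-y|/|x|$. By Cauchy--Schwarz, the contribution of the second
term of $F$ is at most
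\begin{align*}
\frac c2G+C\iint_{\mathcal N}\frac{w(x)|u(x)|^2}{|x|^2|x-y|^{d+2s-2}}\,dx\,dy
\le\frac c2G+C\int\frac{w|u|^2}{|x|^{2s}}\le\frac c2G+C\|u\|_2^2
\end{align*}
in absolute value.

Case 2: $|y|\ge4|x|$. The remaining region is symmetric to this one. Here $|x-y|\approx|y|$, and
$b(x,y)$, $\chi(x)$, $\chi(y)$ are all $O(w(y))$. Expand the square in $F$. Since
$Y(x)-Y(y)=w(y)(x-y)+(w(x)-w(y))x$, the coefficient of $|u(x)|^2$ is
\begin{align*}
2s\,w(y)^2+(d+2s)(w(x)-w(y))\frac{x\cdot(x-y)}{|x-y|^2}\ge-Cw(y)\frac{|x|}{|y|}.
\end{align*}
As $w(y)\le|y|^{2s}$, it follows that
\begin{align*}
\frac{F(x,y)}{|x-y|^{d+2s}}\ge-\frac C{|y|^d}
\Bigl(\frac{|x|}{|y|}|u(x)|^2+|u(x)||u(y)|+|u(y)|^2\Bigr).
\end{align*}
The integral over $|y|\ge4|x|$ is at least $-C\|u\|_2^2$, by Lemma \ref{hardy} for the middle
term and directly for the other two. Inserting both cases in \eqref{ident} proves the lemma.
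\end{proof}

The next lemma says that the gain controls the virial.

\begin{lem}\label{control}
For all radial $u\in H^{2s}(\bR^d)$ and all $R\in2^{\mathbb Z}$,
\begin{align*}
\Bigl|\im\int\bar u\,X\cdot\nabla u\Bigr|\lesssim R^{2s}D_R(u)+\|u\|_2^2 .
\end{align*}
\end{lem}
\begin{proof}
Again take $R=1$. Choose a real $\varphi\in C_c^\infty(I)$ with $\sum_j\varphi(2^{-j}r)^2=1$ for
$r>0$, and let
\begin{align*}
g_j(r)=\varphi(r)\,r^{d/2}\Bigl(\frac{1-w(2^jr)}{1-w(2^j)}\Bigr)^{1/2}u_j(r).
\end{align*}
The factor multiplying $u_j$ is real, is supported in $\operatorname{supp}\varphi$, and is
bounded in $C^1$ uniformly in $j$. Hence $\|g_j\|_{H^s(\bR)}^2\lesssim q_j+m_j$ and
\begin{align*}
\im\int\bar u\,X\cdot\nabla u=|\mathbb S^{d-1}|\sum_j\frac1{1+2^{2sj}}\im\int_\bR\bar g_jg_j' .
\end{align*}
Since $s\ge\frac12$, the last integral is bounded by $\|g_j\|_{H^s(\bR)}^2$. Now sum in $j$.
\end{proof}

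\begin{rem}
The exponent $a=2s$ is used twice. The bound $w\le r^{2s}$ makes the error in Lemma \ref{main}
a multiple of the mass. The bound $w\gtrsim r^{2s}$ near the origin makes the gain large enough
for Lemma \ref{control}.
\end{rem}

\section{Shrinking the radius}

The following lemma is common to all the blow-up proofs below.

\begin{lem}\label{ode}
Let $A,c,\delta,\gamma>0$ and $\kappa\ge1$. Suppose that for each $R\in2^{\mathbb Z}$ we are
given $M_R\in C^1([0,T))$ and $D_R\in C([0,T))$ such that
\begin{enumerate}
\item[(i)] $0\le D_R\le D_{R/2}$, and $\sup_RD_R$ is bounded on compact subsets of $[0,T)$;
\item[(ii)] $M_R'\le-\delta-cD_R+A(R^{-1}+R^{-\kappa})$;
\item[(iii)] $|M_R|\le A(R^\gamma D_R+R+1)$.
\end{enumerate}
Then $T<\infty$.
\end{lem}
\begin{proof}
Suppose $T=\infty$. Fix $R_0\in2^{\mathbb Z}$ so large that
$A(R_0^{-1}+R_0^{-\kappa})\le\delta/2$, and put $J_k(t)=\int_0^tD_{2^{-k}R_0}$ for $k\ge0$. These
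functions are nondecreasing in both $t$ and $k$. By (i) and (iii), $M_R(0)$ is bounded for
$R\le R_0$. Integrating (ii) and using (iii), we find $B\ge1$, independent of $k$ and $t$, with
\begin{align}
J_0+t&\le B(1+J_0'),\label{J0}\\
J_k&\le B\bigl(1+2^{\kappa k}t+2^{-\gamma k}J_k'\bigr).\label{Jk}
\end{align}
By \eqref{J0}, $BJ_0'\ge J_0+1$ for $t\ge B+1$, so $J_0$ grows exponentially. Let
$\ell=2B\kappa/(1-2^{-\gamma})$. We can therefore choose $t_0$ with
\begin{align*}
J_0(t_0)\ge\Theta:=2B(1+t_0+\ell).
\end{align*}
Define $t_{k+1}=t_k+2B\kappa\,2^{-\gamma k}$. Then $t_k\le t_0+\ell$ for all $k$.

We claim that $J_k(t_k)\ge2^{\kappa k}\Theta$ for all $k$. Assume this for some $k$. On
$[t_k,t_{k+1}]$ we have $B(1+2^{\kappa k}t)\le\frac12J_k(t)$, so \eqref{Jk} gives
$J_k'\ge2^{\gamma k}J_k/(2B)$. Thus
\begin{align*}
J_{k+1}(t_{k+1})\ge J_k(t_{k+1})\ge e^\kappa J_k(t_k)\ge2^{\kappa(k+1)}\Theta,
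\end{align*}
which proves the claim. Hence $J_k(t_0+\ell)\to\infty$ as $k\to\infty$, contradicting (i).
\end{proof}

\section{The fractional case}

We keep the notation of Section 2 and assume one of the following:
\begin{align}\label{range}
\frac12\le s<1,\quad p=1+\frac{4s}d;
\qquad\text{or}\qquad
s=\frac12,\quad1+\frac2d<p<1+\frac2{d-1}.
\end{align}
Put $\nu=\frac{d(p-1)}2-2s$. Then $\nu=0$ in the first case and $0<\nu<1$ in the second.

\begin{lem}\label{nonlin}
Assume \eqref{range}. There is $\kappa\ge1$ such that for every $\epsilon>0$, every radial
$u\in H^{2s}$ and every $R>0$,
\begin{align*}
\int w|u|^{p+1}\le\epsilon\bigl(D_R(u)+\nu\|\Lambda^su\|_2^2\bigr)+CR^{-\kappa},
\end{align*}
where $C$ depends only on $d$, $s$, $p$, $\epsilon$ and $\|u\|_2$.
\end{lem}
\begin{proof}
Let $\theta=\max\{\frac{p-1}{4s},\nu\}$. Since $d\ge2$, we have $\theta<1$. The one dimensional
Gagliardo--Nirenberg inequality on $I$ gives
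\begin{align*}
\int_I|u_j|^{p+1}\lesssim(q_j+m_j)^\theta m_j^{\frac{p+1}2-\theta}
\le C(q_j+m_j)^\theta m_j^{1-\theta}.
\end{align*}
Therefore
\begin{align*}
\int w|u|^{p+1}\le C\sum_j\frac{2^{-\nu j}}{R^{2s}+2^{2sj}}(q_j+m_j)^\theta m_j^{1-\theta}.
\end{align*}
If $\nu=0$, the right side is at most $\epsilon D_R(u)+CR^{-2s}$, by Young's inequality and
\eqref{sums}. If $\nu>0$, then $s=\frac12$ and $2^{(\theta-\nu)j}/(R+2^j)\le R^{\theta-\nu-1}$.
By H\"older's inequality and \eqref{sums}, the right side is then at most
$CR^{\theta-\nu-1}\|\Lambda^su\|_2^{2\theta}$. Young's inequality gives the result with
$\kappa=1+\nu/(1-\theta)$.
\end{proof}

We use the same class of solutions as \cite{BHL}. For local existence in this class when
$s=\frac12$, see \cite{BGV}.

\begin{thm}\label{thmF}
Let $d\ge2$ and assume \eqref{range}. If $u\in C([0,T);H^{2s}(\bR^d))$ is a radial solution of
\eqref{F} with $E<0$, then $T<\infty$.
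\end{thm}
\begin{proof}
Under \eqref{range} we have $H^{2s}\subset L^{2p}$. So $u\in C^1([0,T);L^2)$, and the mass and
the energy are conserved. Let $M_R=\im\int\bar u\,X\cdot\nabla u=\langle-i\mathcal Bu,u\rangle$.
Since $-i\mathcal B$ is symmetric on $H^1$, the function $M_R$ is $C^1$ and
\begin{align*}
M_R'=2\langle\mathcal Bu,iu_t\rangle
=2\langle\Lambda^{2s}u,\mathcal Bu\rangle-\frac{p-1}{p+1}\int(d-\chi)|u|^{p+1}.
\end{align*}
Now $0\le\chi\le(d+2)w$ and
\begin{align*}
2s\|\Lambda^su\|_2^2-\frac{d(p-1)}{p+1}\|u\|_{p+1}^{p+1}=d(p-1)E-\nu\|\Lambda^su\|_2^2 .
\end{align*}
Lemma \ref{main} and Lemma \ref{nonlin}, with $\epsilon$ small, yield
\begin{align*}
M_R'\le d(p-1)E-\frac{c_0}2D_R(u)+C(R^{-2s}+R^{-\kappa}).
\end{align*}
After increasing $\kappa$ if necessary, this is hypothesis (ii) of Lemma \ref{ode}. Hypothesis
(iii), with $\gamma=2s$, is Lemma \ref{control}. Hypothesis (i) and the continuity of
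$D_R(u(t))$ follow from the definition of $D_R$ and \eqref{sums}.
\end{proof}

\section{The Zakharov system for dimension $d=2,3$}

From now on $(u,n,v)$ is a radial finite energy solution of \eqref{Z} with $m>0$, and
$d\in\{2,3,4\}$. In \eqref{w} we take $a=2$ if $d=2,3$ and $a=4$ if $d=4$. Write
\begin{align*}
\rho=|u|^2,\qquad K=\|\nabla u\|_2^2,\qquad e=\frac12n^2+n\rho,\qquad
M_R=\int X\cdot\bigl(\im(\bar u\nabla u)+nv\bigr).
\end{align*}
We begin with a weighted form of the radial lemma of Strauss \cite{S}.

\begin{lem}\label{strauss}
We have $\int w\rho^2\le R^{1-d}m^{3/2}\|w^{1/2}\nabla u\|_2$ if $d=2$, and
$\int w\rho^2\le R^{1-d}m^{3/2}K^{1/2}$ if $d=3,4$.
\end{lem}
\begin{proof}
Since $w$ is increasing,
\begin{align*}
w(r)\rho(r)\le2\int_r^\infty w(\tau)|u(\tau)||u'(\tau)|\,d\tau .
\end{align*}
Use $w\le w^{1/2}\tau/R$ if $d=2$, and $w\le(\tau/R)^{d-1}$ if $d=3,4$. Then Cauchy--Schwarz
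bounds $\|w\rho\|_\infty$, and $\int w\rho^2\le m\|w\rho\|_\infty$.
\end{proof}

The next lemma is the local counterpart of Lemma \ref{main}. The identity behind it is due to
Merle \cite{M}.

\begin{lem}\label{virial}
The function $M_R$ is $C^1$, and
\begin{align*}
M_R'\le dH-(d-2)K-2\int w|\nabla u|^2-\frac{d-1}2\|v\|_2^2-\int\chi e+CmR^{-2}.
\end{align*}
\end{lem}
\begin{proof}
Let $\eta=w+rw'\ge w$. Then $\chi=\eta+(d-1)w$, and $\nabla X$ acts on radial vectors as
multiplication by $1-\eta$. Suppose first that the solution is smooth. Since $v$ is curl free,
$v\dv v=\dv(v\otimes v)-\frac12\nabla|v|^2$. Integration by parts gives
\begin{align*}
\frac d{dt}\im\int\bar u\,X\cdot\nabla u
&=2\int(1-\eta)|\nabla u|^2+\frac12\int\rho\,\Delta\chi+2\langle\mathcal Bu,nu\rangle,\\
\frac d{dt}\int nX\cdot v
&=\int(1-\eta)|v|^2+\frac12\int(d-\chi)(n^2-|v|^2)-\int nX\cdot\nabla\rho .
\end{align*}
The two coupling terms add up to $\int(d-\chi)n\rho$. Using the definition of $H$, we get
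\begin{align}\label{Zid}
M_R'=dH-\int(d-2+2\eta)|\nabla u|^2-\int\Bigl(d-1+\eta-\frac\chi2\Bigr)|v|^2
-\int\chi e+\frac12\int\rho\,\Delta\chi .
\end{align}

For a finite energy solution, apply a radial mollifier $S_\epsilon$ to \eqref{Z} and repeat the
computation for $S_\epsilon(u,n,v)$. Only the coupling terms need attention. They are now
\begin{align*}
2\langle\mathcal BS_\epsilon u,S_\epsilon(nu)\rangle
-\int(S_\epsilon n)\,X\cdot S_\epsilon\nabla\rho .
\end{align*}
Both $nu$ and $\nabla\rho$ lie in $L^{4/3}$, because $H^1\subset L^4$. For radial $u$ and
$2\le d\le4$ we have $\||X|u\|_\infty\le C_R\|u\|_{H^1}$, so $Xnu$ and $X\cdot\nabla\rho$ lie in
$L^2$. By Young's inequality the commutator $[X,S_\epsilon]$ has norm $O(\epsilon^{1-d/4})$ from
$L^{4/3}$ to $L^2$, and norm $O(\epsilon)$ on $L^2$. Hence it tends to zero strongly from
$L^{4/3}$ to $L^2$. The coupling terms therefore converge to $\int(d-\chi)n\rho$, with bounds
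that are locally uniform in time. This proves \eqref{Zid} in integrated form. The right side of
\eqref{Zid} is continuous in $t$, so $M_R$ is $C^1$.

Finally $|\Delta\chi|\le CR^{-2}$, and
$d-1+\eta-\frac\chi2=\frac\eta2+(d-1)(1-\frac w2)\ge\frac{d-1}2$.
\end{proof}

For $d=3,4$ we can allow some positive energies. Let $Q$ be the positive radial $H^1$ solution
of $-\Delta Q+Q=Q^3$ in $\bR^3$, and let $W=(1+|x|^2/8)^{-1}$ in $\bR^4$. Set
\begin{align*}
K_*=\|Q\|_2^2\|\nabla Q\|_2^2/m\quad(d=3),\qquad K_*=\|\nabla W\|_2^2\quad(d=4).
\end{align*}
The blow-up region below the ground state is
\begin{align}\label{below}
dH<(d-2)K_*,\qquad K(0)>K_* .
\end{align}

\begin{lem}\label{trap}
Let $d=3,4$. If $H<0$, then \eqref{below} holds. If \eqref{below} holds, then there are
$\delta,\epsilon_0>0$ such that $dH-(d-2)K(t)\le-\delta-\epsilon_0K(t)$ on $[0,T)$.
\end{lem}
\begin{proof}
The sharp Gagliardo--Nirenberg and Sobolev inequalities \cite{W,T} read
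$\|u\|_4^4\le\frac4dK_*(K/K_*)^{d/2}$. Since $e\ge-\frac12\rho^2$,
\begin{align*}
H\ge K-\frac2dK_*(K/K_*)^{d/2}.
\end{align*}
If $H<0$, this forces $K>K_*$. At $K=K_*$ the right side equals $\frac{d-2}dK_*$. So under
\eqref{below} the continuous function $K(t)$ stays above $K_*$. Choose $0<\epsilon_0<1$ so small
that $\delta=(d-2-\epsilon_0)K_*-dH$ is positive.
\end{proof}

\begin{thm}\label{thmZ}
Let $(u,n,v)$ be a radial finite energy solution of \eqref{Z} on $[0,T)$. Suppose that $d=2$ and
$H<0$, or that $d=3$ and \eqref{below} holds (in particular, if $H<0$). Then $T<\infty$.
\end{thm}
\begin{proof}
Put
\begin{align*}
D_R=\int\bigl(w^{3-d}|\nabla u|^2+wn^2+|v|^2\bigr).
\end{align*}
Since $w\le1$ and $w$ increases as $R$ decreases, hypothesis (i) of Lemma \ref{ode} holds.

We have $-e\le-\frac14n^2+\rho^2$ and $2w\le\chi\le5w$. Insert this in Lemma \ref{virial}, and
use Lemma \ref{trap} if $d=3$. With Lemma \ref{strauss} we find $c,\delta>0$ such that
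\begin{align*}
M_R'&\le-\delta-2cD_R+5R^{1-d}m^{3/2}D_R^{1/2}+CmR^{-2}\\
&\le-\delta-cD_R+C(R^{2-2d}+R^{-2}).
\end{align*}
This gives (ii) with $\kappa=4$.

As $a=2$, we have $|X|=R\sqrt{w(1-w)}\le Rw^{1/2}$. Therefore
\begin{align*}
|M_R|\le R\bigl(m^{1/2}\|w^{1/2}\nabla u\|_2+\|w^{1/2}n\|_2\|v\|_2\bigr)\le R(D_R+m).
\end{align*}
This gives (iii) with $\gamma=1$, and Lemma \ref{ode} applies.
\end{proof}

\begin{rem}
By the local theory \cite{BC,GTV}, the energy norm is unbounded as $t$ approaches the maximal
time. In dimension $d=2$ or $3$, let $Q$ be the ground state of $-\Delta Q+Q=Q^3$. The data
$(\lambda Q,-\lambda^2Q^2,0)$ satisfy the hypotheses of Theorem \ref{thmZ} for every $\lambda>1$.
So the standing wave $(e^{it}Q,-Q^2,0)$ is unstable by finite time blow-up.
\end{rem}

\section{The case $d=4$}

In four dimensions Lemma \ref{strauss} needs $w\le(r/R)^3$, and then $\int wn^2$ does not control
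$M_R$. We recover the missing part of $\|n\|_2^2$ from a second functional. A related term is
built into the virial of \cite{GNW,GN}. Write $v=-\nabla\phi$ with $\phi\in\dot H^1(\bR^4)$.
Then $\phi_t=n+\rho$ and $n_t=\Delta\phi$, and Hardy's inequality reads
$\|\phi/|x|\|_2\le\|v\|_2$. Let
\begin{align*}
L_R=\int(1-w)\,n\phi .
\end{align*}

\begin{lem}\label{L}
The function $L_R$ is $C^1$, it satisfies $|L_R|\le R\|n\|_2\|v\|_2$, and
\begin{align*}
-L_R'\le-H+K+\frac52\|v\|_2^2-\frac12\int(1-w)n^2+\int we .
\end{align*}
\end{lem}
\begin{proof}
The bound on $L_R$ follows from $r(1-w)\le R$ and Hardy's inequality. We have
$(1-w)\phi\in C_tH^1\cap C^1_tL^2$ and $n\in C_tL^2\cap C^1_tH^{-1}$. So $L_R$ is $C^1$ and
\begin{align*}
L_R'=\int(1-w)\Bigl(\frac12n^2+e\Bigr)-\int\nabla\phi\cdot\nabla\bigl((1-w)\phi\bigr).
\end{align*}
Since $|\nabla w|\le1/r$, Hardy's inequality bounds the last integral by $2\|v\|_2^2$. It remains
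to substitute $\int e=H-K-\frac12\|v\|_2^2$.
\end{proof}

\begin{thm}\label{thmZ4}
Let $d=4$ and let $(u,n,v)$ be a radial finite energy solution of \eqref{Z} on $[0,T)$. If
\eqref{below} holds (in particular, if $H<0$), then $T<\infty$.
\end{thm}
\begin{proof}
Take $\delta$ and $\epsilon_0$ from Lemma \ref{trap}. Choose $0<\epsilon\le\epsilon_0/2$ with
$\epsilon|H|\le\delta/2$, and put $\widetilde M_R=M_R-\epsilon L_R$. Note that
$\epsilon\le\frac12$. By Lemmas \ref{virial}, \ref{trap} and \ref{L},
\begin{align*}
\widetilde M_R'\le-\frac\delta2-\frac{\epsilon_0}2K-\frac14\|v\|_2^2
-\frac\epsilon2\int(1-w)n^2-\int(\chi-\epsilon w)e+CmR^{-2}.
\end{align*}
Since $3w\le\chi-\epsilon w\le8w$, we have
$-(\chi-\epsilon w)e\le-\frac34wn^2+8w\rho^2$. Let $D=K+\|n\|_2^2+\|v\|_2^2$. Lemma \ref{strauss}
and Young's inequality give
\begin{align*}
\widetilde M_R'\le-\frac\delta2-cD+C(R^{-6}+R^{-2}).
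\end{align*}
Also $|X|\le R$, so $|\widetilde M_R|\le R(D+m)$. Lemma \ref{ode} applies with $D_R=D$,
$\gamma=1$ and $\kappa=6$.
\end{proof}

\end{document}
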